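\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathbb X}\newcommand{\Sph}{\mathbb S}
\newcommand{\Os}{\mathcal O}\newcommand{\As}{\mathcal A}
\newcommand{\Ks}{\mathcal K}\newcommand{\Ls}{\mathcal L}
\newcommand{\Ts}{\mathcal T}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\dlog}{dlog}
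\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\TC}{TC}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Vect}{Vect}

\title{A Hodge--Tate decomposition for continuous $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hodge--Tate decomposition for the continuous algebraic
$K$-theory of a smooth proper rigid space $X$ over a complete
algebraically closed extension of $\Q_p$. In every degree, and
integrally, the \'etale $K$-theory of $X$ is a direct summand of its
$v$-topological $K$-theory, and the complement is an explicit sum of
Hodge cohomology groups. This extends the decomposition with
$\G_m$-coefficients of Heuer and Gerth from weight one to all weights.
No assumption is made on the reduction of $X$. We also construct
higher weight analogues of the topological torsion Picard variety,
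treat smooth proper families, and give an application to $v$-vector
bundles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hodge--Tate decomposition}
Fix a complete algebraically closed extension $C$ of $\Q_p$ and a
smooth proper rigid space $X$ over $C$. The Hodge--Tate decomposition
\begin{equation}\label{eq:HT}
H^i_{\et}(X,\Q_p)\otimes_{\Q_p}C=H^i_v(X,\Os)
=\bigoplus_{a+b=i}H^a(X,\Omega^b_X)(-b)
\end{equation}
goes back to Tate and Faltings. In this generality it is due to
Scholze \cite{Sch13a,Sch13b} and Bhatt--Morrow--Scholze \cite{BMS}.
It can be read as a comparison between the \'etale cohomology and the
$v$-cohomology of $\G_a$. Heuer \cite{HeuL} found a similar
comparison for line bundles, and Gerth \cite[Thm.~1.1]{Ger} proved
one in all degrees for every locally $p$-divisible rigid group. For
$\G_m$ it reads
\begin{equation}\label{eq:Gerth}
H^i_v(X,\G_m)=H^i_{\et}(X,\G_m)\oplus
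\bigoplus_{a+b=i,\ b>0}H^a(X,\Omega^b_X)(-b).
\end{equation}

Units, line bundles and Brauer classes make up the weight one part of
\'etale $K$-theory. The higher weights, which carry the classes of
vector bundles and of cycles of higher codimension, are not governed
by rigid groups. We show that they satisfy a Hodge--Tate
decomposition nevertheless.

Let $\Ks$ be the continuous $K$-theory of Morrow \cite{Mor} and
Kerz--Saito--Tamme \cite{KST}; see \cite[\S4]{DYZ} for a recent
account. For $\tau\in\{\et,v\}$ we write $K_n^\tau(X)$ for the $n$-th
homotopy group of the $\tau$-cohomology of $X$ with coefficients in
$\Ks$. Thus $K_n^v(X)$ is assembled from the $K$-theory of the
perfectoid algebras over $X$.

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
A $\BdR/\xi^2$-lift $\X$ of $X$ and a system of exponentials for $C$
determine, for every $n\in\Z$, a decomposition
\[
K_n^v(X)=K_n^{\et}(X)\oplus
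\bigoplus_{j\ge1}\ \bigoplus_{a+b=2j-1-n}\
\bigoplus_{0\le m<\min(b,j)}H^a(X,\Omega_X^b)(m-b),
\]
natural in $\X$. In particular, $K_n^{\et}(X)\to K_n^v(X)$ is
injective.
\end{thm}

Both choices can always be made, and the second does not involve $X$
(Definition \ref{def:exp}). The integer $j$ is the weight. The
summands with $j=1$ are those of \eqref{eq:Gerth} for $i=1-n$. In
higher weight, a Hodge group may occur several times. For a surface,
for instance,
\begin{align*}
K_0^v(X)=K_0^{\et}(X)&\oplus H^0(X,\Omega^1)(-1)\oplus
H^2(X,\Omega^1)(-1)\\
&\oplus H^1(X,\Omega^2)(-2)\oplus H^1(X,\Omega^2)(-1).
\end{align*}
No completion or localization is applied to the groups in the
theorem. The Hodge summands are uniquely divisible, so they are
invisible to $K$-theory with finite coefficients.

\subsection{The logarithm on $K$-theory}
Heuer and Gerth study a rigid group $G$ through the maps
$G\leftarrow\widehat G\to\operatorname{Lie}(G)\otimes\G_a$, where
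$\widehat G$ is the topologically $p$-torsion subgroup. We use a
diagram of the same shape,
\[
\Ks\longleftarrow\widehat\Ks\xrightarrow{\ \log\ }
\bigoplus_{j\ge1}\D_j[2j-1].
\]
Here $\D_j$ is the derived de Rham complex over $\Q_p$ modulo the
$j$-th step of its Hodge filtration. The logarithm comes from
Beilinson's comparison of relative $K$-theory with cyclic homology
\cite{Bei14}, as generalized by Antieau--Mathew--Morrow--Nikolaus
\cite{AMMN}. The cofibres of both arrows commute with tilde-limits,
so their \'etale and $v$-cohomology agree. For the left arrow, this
is a variant of an observation of Scholze \cite[\S8]{Sch24}. For the
right arrow, it rests on the work of Clausen--Mathew--Morrow
\cite{CMM}. This gives an exact description of the failure of
$v$-descent for $\Ks$ on any smooth rigid space, and shows that there
is no failure on perfectoid spaces (Theorem \ref{thm:local}).

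The main step towards Theorem \ref{intro:main} is the surjectivity of
the logarithm on the cohomology of a proper space.

\begin{thm}[Theorem \ref{thm:log}]\label{intro:log}
For $\tau\in\{\et,v\}$ and $n\in\Z$, there is a natural exact
sequence
\[
0\to K^{\et}_{n+1}(X;\Q_p/\Z_p)\to\widehat K^\tau_n(X)
\xrightarrow{\log}\bigoplus_{j\ge1}H_\tau^{2j-1-n}(X,\D_j)\to0 .
\]
\end{thm}

In \cite{Ger}, the logarithm is split by representing cohomology
functors by rigid groups and applying the exponentials of
Heuer--Werner--Zhang \cite{HWZ}. That method does not apply here,
since $\D_j$ restricts to $\BdR/\xi^j$ on perfectoid spaces, which is
not a rigid group for $j>1$. Instead, we let the $p$-adic stable
cohomotopy of $X$ act on classes in $\widehat\Ks(C)$. By Scholze's
primitive comparison theorem, the resulting classes have all possible
logarithms. Everything is thereby reduced to the point, where it
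follows from Suslin's computation of the $K$-theory of $C$ with
finite coefficients. For line bundles, this construction is the
familiar one that attaches a $v$-line bundle to a character of the
fundamental group \cite{HeuL}.

\subsection{The geometric version}
Let $\pi\colon X\to S$ be a smooth proper morphism of seminormal
rigid spaces over $C$. We write $\mathbf K_n^\tau$ and
$\widehat{\mathbf K}_n^\tau$ for the \'etale sheaves on $\Perf_S$
attached to $Y\mapsto K_n^\tau(X\times_SY)$ and
$Y\mapsto\widehat K_n^\tau(X\times_SY)$. They are the $K$-theoretic
counterparts of the diamantine higher direct images of \cite{Ger}.

\begin{thm}[Theorem \ref{thm:rel}]
The map $\mathbf K_n^{\et}\to\mathbf K_n^v$ is injective. Its
cokernel is a successive extension of the vector bundles
$R^a\pi_*\Omega^b_{X/S}(m-b)$, with indices as in Theorem
\ref{intro:main}.
\end{thm}

Theorem \ref{intro:log} also holds for these sheaves. For
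$S=\Spa(C)$, it shows that $\widehat{\mathbf K}_n^\tau$ is an
extension of a group built from copies of $\G_a$ by a discrete
$p$-primary torsion group. These groups take the place of the
topological torsion Picard variety in higher weight.

\subsection{Application to $v$-vector bundles}
Every $v$-vector bundle on $X$ has a class in $K_0^v(X)$. Theorem
\ref{intro:main} projects it to a class in $K_0^{\et}(X)$ that has
the same image in $K$-theory with finite coefficients, and the same
reduction modulo $p$ up to $p$-power torsion (Corollary
\ref{cor:bundles}). This is a $K$-theoretic analogue of passing to
the underlying bundle of a Higgs bundle in the $p$-adic Simpson
correspondence \cite{HeuS}, and its proof does not use that
correspondence.

Our results concern sheafified continuous $K$-theory. We do not
address whether a continuous class comes from an actual perfect
complex on $X$, which is the algebraization problem left open in
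\cite{BEK}.

\subsection*{Notations and conventions}
\begin{itemize}
\item Adic spaces live over $\Spa(C)=\Spa(C,\Os_C)$. We denote by
$\Perf_S$ the category of affinoid perfectoid spaces over $S$, with a
set-theoretic cutoff of uncountable cofinality.
\item We use the good adic spaces of \cite[\S2.1]{Ger}. They include
all spaces that are smooth over a perfectoid space, and they are
stable under \'etale maps. We write $\As$ for the category of good
affinoid spaces. If $\Spa(R,R^+)\in\As$, then $R^+$ is $p$-adically
complete \cite[Prop.~2.4]{Ger}.
\item For a spectrum $M$, we write $M^\wedge$ for its $p$-completion,
$M_{\le n}$ and $M_{\ge n}$ for its truncations, and
$M/p^\infty=\cofib(M\to M[1/p])$. On presheaves these operations are
performed objectwise. Recall that $M$ is $p$-complete if and only if
its homotopy groups are derived $p$-complete.
\item Complexes are regarded as spectra, with $H^i=\pi_{-i}$.
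Cohomological truncations are denoted by $t^{\le m}$ and $t^{>m}$.
The letter $K$ denotes non-connective $K$-theory.
\end{itemize}

\section{Preliminaries}

\subsection{Cohomology with coefficients in spectra}
\begin{definition}
Let $F$ be a presheaf of spectra on $\As$ and let $Z$ be a good adic
space. We set
\[
F_\tau(Z)=\varprojlim_n R\Gamma_\tau(Z,F_{\le n}),\qquad
D(Z,F)=\cofib\bigl(F_{\et}(Z)\to F_v(Z)\bigr).
\]
For $\tau=\et$ we sheafify $F_{\le n}$ on $Z_{\et}$. For $\tau=v$ we
sheafify its restriction to $\Perf_Z$.
\end{definition}

If $F$ is a complex with finitely many non-zero cohomology sheaves,
then $F_\tau(Z)$ is its usual hypercohomology.

The functors $F\mapsto F_\tau(Z)$ and $F\mapsto D(Z,F)$ are exact.
Indeed, for a fibre sequence $F'\to F\to F''$, the towers
$F'_{\le n}$ and $\fib(F_{\le n}\to F''_{\le n})$ are
pro-isomorphic. Moreover, if $F=\bigoplus_{j\ge1}F^j$ with $F^j$
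$j$-connective, then each $F_{\le n}$ is a finite sum, and so
\begin{equation}\label{eq:prod}
F_\tau(Z)=\prod_jF^j_\tau(Z).
\end{equation}

\subsection{Finitary presheaves}
For a cofiltered system in $\As$, the notation
$Y\approx\varprojlim Y_i$ means that $|Y|=\varprojlim|Y_i|$ and that
$\varinjlim\Os(Y_i)\to\Os(Y)$ has dense image. In this case
\begin{equation}\label{eq:tilde}
\Os^+(Y)=\bigl(\varinjlim\Os^+(Y_i)\bigr)^\wedge .
\end{equation}
Indeed, by quasi-compactness, a function on $Y_i$ that is bounded by
$1$ on $Y$ is bounded by $1$ on some $Y_{i'}$. Together with density,
this shows that both sides agree modulo every power of $p$.

\begin{definition}
A presheaf of spectra $F$ on $\As$ is \emph{finitary} if
$F(Y)=\varinjlim F(Y_i)$ whenever $Y\approx\varprojlim Y_i$ and $Y$
is perfectoid.
\end{definition}

Finitary presheaves are stable under shifts, extensions and colimits.
A geometric point $\Spa(C',C'^+)$ is the tilde-limit of its affinoid
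\'etale neighbourhoods. Hence the \'etale stalks of a finitary
presheaf are its values at geometric points.

\begin{proposition}\label{prop:finitary}
If $F$ is finitary, then $D(Z,F)=0$ for every good adic space $Z$.
\end{proposition}

\begin{proof}
Let $P=\pi_nF$ and let $Y\approx\varprojlim Y_i$ with $Y$ perfectoid.
Standard-\'etale spaces $U\to Y$, their morphisms and their finite
covers descend to some $Y_i$, and then $U\approx\varprojlim U_i$
\cite[Lemmas 3.7 and 3.19]{Ger}. Sheafification is computed by
filtered colimits and finite limits. Therefore the \'etale
sheafification $P^\#$ satisfies $P^\#(Y)=\varinjlim P^\#(Y_i)$.

By a theorem of Heuer, an abelian \'etale sheaf with this property is
a $v$-sheaf, and its \'etale and $v$-cohomology agree
(\cite[Prop.~2.14]{HeuG}, \cite[Prop.~3.11]{Ger}). The descent
spectral sequence gives the claim for each $F_{\le n}$, and we pass
to the limit.
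\end{proof}

\subsection{$p$-complete presheaves}\label{sec:complete}
We call a presheaf of spectra $E$ on $\Perf_C$ \emph{complete} if its
values are $p$-complete and it turns finite disjoint unions into
products. Truncations and homotopy presheaves of complete presheaves
are complete. In this subsection, $X$ is a smooth proper rigid space.

\begin{lemma}\label{lem:complete}
If $E$ is complete, then the $v$-sheafification of each $\pi_nE$ is
derived $p$-complete, and $E_v(X)$ is $p$-complete.
\end{lemma}

\begin{proof}
Let $P=\pi_nE$. Since $P$ turns finite disjoint unions into products,
its sheafification $P^\#$ can be computed using covers by a single
affinoid perfectoid space. Countably many such covers have a common
refinement, namely their fibre product. It follows that
$(\prod_{\mathbb N}P)^\#=\prod_{\mathbb N}P^\#$.

The endomorphism $(x_k)\mapsto(x_k-px_{k+1})$ of
$\prod_{\mathbb N}P$ is bijective by assumption. Hence so is the same
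endomorphism of $\prod_{\mathbb N}P^\#$. The $v$-topos is replete, so
countable products are exact \cite[\S3.1]{BS}. Thus $P^\#$ is derived
$p$-complete, and so is $R\Gamma_v(X,P^\#)$.

Each homotopy group of $R\Gamma_v(X,E_{\le n})$ can be computed from
a truncation of $E$ with finitely many homotopy presheaves. Hence
this spectrum is $p$-complete, and so is the limit over $n$.
\end{proof}

Let $\Sph$ be the constant presheaf with value the sphere spectrum,
and put
\[
A^i(X)=\pi_{-i}\bigl(\Sph_v(X)^\wedge\bigr).
\]
The positive stable stems are finite. The groups $H^i(X,\Z/p)$ are
finite and vanish for $i>2\dim X$ \cite[Thm.~1.1]{Sch13a}. Therefore
the Hurewicz map $A^i(X)\to H^i_{\et}(X,\Z_p)$ has finite kernel and
cokernel, and
\begin{equation}\label{eq:A}
A^i(X)[1/p]=H^i_{\et}(X,\Q_p).
\end{equation}

Now let $E$ be complete. An element $e\in\pi_kE(C)$ is a map of
presheaves $\Sph[k]\to E$. By Lemma \ref{lem:complete}, the induced
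map $\Sph_v(X)[k]\to E_v(X)$ extends uniquely to the $p$-completion.
We obtain a pairing, natural in $X$ and $E$,
\begin{equation}\label{eq:pairing}
A^i(X)\otimes_{\Z_p}\pi_kE(C)\longrightarrow\pi_{k-i}E_v(X),\qquad
\alpha\otimes e\mapsto\alpha\cdot e .
\end{equation}
It is $\Z_p$-bilinear because additive maps between derived
$p$-complete groups are $\Z_p$-linear. If $E=P$ is a presheaf of
abelian groups, then $e$ extends to a map of sheaves
$\underline{\Z_p}\to P^\#$. In that case $\alpha\cdot e$ is the image
of the Hurewicz class of $\alpha$ under this map.

\subsection{Derived de Rham complexes}
We write $L\Omega^{<j}$ for the derived de Rham complex modulo the
$j$-th step of its Hodge filtration. Its graded pieces are
$\wedge^mL[-m]$ for $0\le m<j$. We first recall the $p$-adic form of
the weight decomposition of cyclic homology.

\begin{lemma}\label{lem:HKR}
For maps of animated rings $A\to A'$, there are natural equivalences
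\begin{align*}
\HH(A'/A)^\wedge[1/p]&\simeq
\bigoplus_{m\ge0}(\wedge^mL_{A'/A})^\wedge[1/p][m],\\
\HC(A'/A)^\wedge[1/p]&\simeq
\bigoplus_{j\ge1}(L\Omega^{<j}_{A'/A})^\wedge[1/p][2j-2].
\end{align*}
\end{lemma}

\begin{proof}
Suppose first that $A$ is a polynomial ring over $\Z$ and $A'$ is a
polynomial ring over $A$. The formula
$a_0\otimes\dots\otimes a_m\mapsto\frac1{m!}a_0\,da_1\cdots da_m$
defines a map of mixed complexes from the Hochschild complex to
$\Omega^*_{A'/A}\otimes\Q$ \cite[\S2.3]{Lod}. It induces a map from
$\HH$ to $\Omega^m[m]\otimes\Q$, and a map from $\HC$ to
$\Omega^{<j}[2j-2]\otimes\Q$. These become integral after
multiplication by $m!$ and $(j-1)!$ respectively.

Take the sum of the integral maps over $m$, respectively over $j$. By
the Hochschild--Kostant--Rosenberg theorem, applied in the cyclic
case to each column of the cyclic bicomplex, the $n$-th homology
group of the cone is killed by a positive integer depending only on
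$n$. This property survives left Kan extension. So the cone vanishes
after $p$-completing and inverting $p$.
\end{proof}

\begin{definition}
For $\Spa(R,R^+)\in\As$ and $j\ge1$, we set
\[
\D_j(R,R^+)=(L\Omega^{<j}_{R^+/\Z})^\wedge[1/p],\qquad
B_j=\D_j(C,\Os_C).
\]
The Hodge filtration $\Fil^m\D_j$ has graded pieces
$\gr^m=(\wedge^mL_{R^+/\Z})^\wedge[1/p][-m]$, for $0\le m<j$.
\end{definition}

If $R$ is perfectoid, then $L_{R^+/\Os_C}^\wedge=0$, while
$L^\wedge_{\Os_C/\Z}=\Os_C\{1\}[1]$ for an $\Os_C$-lattice
$\Os_C\{1\}\subset C(1)$ \cite[Lemma 3.14 and \S8.2]{BMS}. Hence on
$\Perf_C$ we have $\gr^m=\Os(m)$, and $\D_j$ is a $v$-sheaf of
$\underline{\Q_p}$-modules. It is known to be $\BdR/\xi^j$
\cite{Bei12,GL}, but we only use its filtration.

\begin{proposition}\label{prop:gr}
Let $Z$ be smooth over a perfectoid space $Y$, and let
$\nu\colon Z_v\to Z_{\et}$ be the projection. The natural map
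identifies the sheafification of $\gr^m$ on $Z_{\et}$ with
$t^{\le m}R\nu_*\Os(m)$.
\end{proposition}

For $m=1$ and $Y=\Spa(C)$, compare \cite[Prop.~8.15]{BMS} and
\cite[\S7.2]{Guo}.

\begin{proof}
\emph{Step 1.} Call a connective complex $M$ \emph{negligible} if
$M^\wedge[1/p]=0$. A derived $p$-complete torsion group has bounded
exponent \cite{Bha}. So it is equivalent to ask that each
$\pi_n(M^\wedge)$ be killed by a power of $p$. Negligible complexes
are therefore stable under extensions, geometric realizations, and
tensor products with connective complexes.

Call a map $A\to A'$ \emph{rig-\'etale} if $\wedge^kL_{A'/A}$ is
negligible for all $k\ge1$. By the transitivity filtration, such maps
are stable under composition, and
$A'\otimes_A\wedge^mL_{A/\Z}\to\wedge^mL_{A'/\Z}$ has negligible
cone. There are two basic examples.
\begin{enumerate}
\item[(a)] $A'$ is the derived quotient $A[x]/(g)$, and the
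derivative $g'$ divides a power of $p$ in $\pi_0A'$. In this case
$\wedge^kL_{A'/A}$ is a shift of the cone of $g'$ on $A'$.
\item[(b)] The cone of $A\to A'$ is negligible. Then so is the cone
of $A'\to\HH(A'/A)$, by the cyclic bar construction, and Lemma
\ref{lem:HKR} applies.
\end{enumerate}

\emph{Step 2.} We may assume that $Y=\Spa(A,A^+)$ and that $Z$ is
\'etale over the torus $\Spa(P[1/p],P)$, where
$P=A^+\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. A basis of
$Z_{\et}$ is obtained from the torus by iterating maps
$(B,B^+)\to(R,R^+)$ of three kinds:
\[
R=B\langle f\rangle,\qquad R=B\langle1/f\rangle,\qquad R=B[x]/(g),
\]
where $f\in B$, and $g\in B^+[x]$ is monic and separable over $B$. In
the first two cases put $g=p^k(x-f)$ or $g=p^k(fx-1)$, where
$p^kf\in B^+$. As $B$ is uniform, multiplication by $g$ on
$B\langle x\rangle$ is then injective with closed image
\cite[Lemma 2.8.8]{KL}.

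In all three cases, the derived quotient $R_0=B^+[x]/(g)$ satisfies
$R_0^\wedge[1/p]=R$. So $B^+\to R_0$ is of type (a), and $R_0\to R^+$
is of type (b). It follows that $P\to R^+$ is rig-\'etale for every
member $\Spa(R,R^+)$ of the basis.

\emph{Step 3.} We have
$L^\wedge_{P/\Z}=P\{1\}[1]\oplus\bigoplus_iP\dlog T_i$. Let $u$ be a
basis of $C(1)$. By Step 2, the $b$-th cohomology sheaf of $\gr^m$
vanishes unless $0\le b\le m$. In that range it is free over $\Os_Z$
on the products
\[
u^{m-b}\dlog T_{i_1}\cdots\dlog T_{i_b},\qquad i_1<\dots<i_b .
\]
On the other side, we have naturally in $Z$
\begin{equation}\label{eq:Rnu}
R^b\nu_*\Os=\wedge^bR^1\nu_*\Os=\Omega^b_{Z/Y}(-b)
\end{equation}
by \cite[Prop.~3.23]{Sch13b} and \cite[Prop.~2.9]{HeuM}. The maps
$\gr^m\to R\nu_*\Os(m)$ are $\Os_Z$-linear and multiplicative in $m$,
and they send $u$ to $u$. So it suffices to see that the images of
the $\dlog T_i$ form a basis of $R^1\nu_*\Os(1)$. By naturality this
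can be checked for the torus over $C$, where it follows from
\cite[Prop.~8.15]{BMS}.
\end{proof}

\subsection{Continuous $K$-theory}
\begin{definition}
We define presheaves of spectra on $\As$ by
\begin{align*}
\Ks(R,R^+)&=K(R)\sqcup_{K(R^+)}\varprojlim_rK(R^+/p^r),\\
\Ks^\circ(R,R^+)&=\fib\bigl(\varprojlim_rK(R^+/p^r)\to K(R^+/p)\bigr),
\end{align*}
and we put
\[
\overline\Ks=\cofib(\Ks^\circ\to\Ks),\quad
\Ls=\Ks^\circ[1/p],\quad \Ts=\Ks/p^\infty,\quad
\widehat\Ks=\Ks\times_{\Ks[1/p]}\Ls .
\]
The projection $\widehat\Ks\to\Ls$ is denoted by $\log$. We write
$K_n^\tau(Z)$, $\widehat K_n^\tau(Z)$ and $K_n^\tau(Z;\Q_p/\Z_p)$ for
the $n$-th homotopy groups of $\Ks_\tau(Z)$, $\widehat\Ks_\tau(Z)$
and $\Ts_\tau(Z)$.
\end{definition}

The weight one analogues of $\Ks^\circ$, $\widehat\Ks$, $\Ks$ and
$\Ls$ are $1+p\Os^+$, $\widehat\G_m$, $\G_m$ and $\G_a$. By
construction there are fibre sequences
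\begin{equation}\label{eq:two}
\widehat\Ks\to\Ks\to\overline\Ks[1/p],\qquad
\widehat\Ks\xrightarrow{\log}\Ls\to\Ts .
\end{equation}

\begin{proposition}\label{prop:K}
\begin{enumerate}
\item The presheaf $\Ks^\circ$ has $p$-complete values, and
$\Ls\simeq\bigoplus_{j\ge1}\D_j[2j-1]$.
\item The presheaves $\overline\Ks$, $\Ts$ and $\Ks/N$, for $N\ge1$,
are finitary.
\item The \'etale homotopy sheaves of $\Ts$ are $\Q_p/\Z_p(j)$ in
degree $2j\ge0$, and they vanish in all other degrees.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider a nilpotent ideal in a ring in which $p$ is nilpotent.
Each of its relative $K$-groups is killed by a power of $p$
\cite[Thm.~A]{GH}. Its relative $K$-theory is therefore $p$-complete,
and it agrees with $p$-completed relative $\TC$ \cite{McC}. If $A$ is
$p$-torsionfree, then $\TC(A)^\wedge=\varprojlim\TC(A/p^r)^\wedge$
\cite[\S5]{CMM}. Hence
\begin{equation}\label{eq:TC}
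\Ks^\circ(R,R^+)=\TC(R^+,(p))^\wedge .
\end{equation}
By \cite[Thm.~2.20]{AMMN}, there is an equivalence
$\TC(A,(p))^\wedge[1/p]\simeq\HC(A/\Z)^\wedge[1/p][1]$, natural in
the ring $A$. Now apply Lemma \ref{lem:HKR}.

(2) Write $K(A\text{ on }p)=\fib(K(A)\to K(A[1/p]))$. Then
\[
\overline\Ks(R,R^+)=\cofib\bigl(K(R^+\text{ on }p)\to K(R^+/p)\bigr).
\]
Both terms commute with filtered colimits of rings. Both are
unchanged when a $p$-torsionfree ring is replaced by its
$p$-completion; for the first term this is excision
\cite[Thm.~7.1]{TT}. By \eqref{eq:tilde}, $\overline\Ks$ is finitary.

The functor $\TC/p$ is also unchanged by $p$-completion, and it
commutes with filtered colimits \cite[Thm.~G]{CMM}. So $\Ks^\circ/p$
is finitary by \eqref{eq:TC}. Integers prime to $p$ act invertibly on
$\Ks^\circ$. The claims for $\Ks/N$ and $\Ts$ follow by taking
extensions and colimits.

(3) Let $\Spa(C',C'^+)$ be a geometric point. Valuation rings have no
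negative $K$-groups \cite{KM}. The same holds for $C'^+/p$, whose
reduction is a valuation ring. For a henselian pair, connective
relative $K$-theory agrees with relative $\TC$ modulo $p$
\cite[Thm.~A]{CMM}. By \eqref{eq:TC}, the map
$K(C'^+)\to\varprojlim K(C'^+/p^r)$ is thus an equivalence modulo
$p$. So $\Ts(C',C'^+)=K(C')/p^\infty$.

By Suslin's theorems \cite{Sus83,Sus84}, this spectrum agrees with
$K(C)/p^\infty$ and has the stated homotopy groups. By (2), the map
to $\Ts$ from the constant presheaf $K(C)/p^\infty$ is an equivalence
on \'etale stalks.
\end{proof}

\section{The Hodge--Tate decomposition for $K$-theory}

\subsection{The failure of $v$-descent}
\begin{thm}\label{thm:local}
Let $Z$ be smooth over a perfectoid space $Y$. There are natural
equivalences
\[
D(Z,\Ks)\xleftarrow{\ \sim\ }D(Z,\widehat\Ks)
\xrightarrow[\log]{\ \sim\ }\prod_{j\ge1}D(Z,\D_j)[2j-1].
\]
Moreover, $D(Z,\D_j)$ has a finite filtration with graded pieces
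\[
R\Gamma_{\et}(Z,\Omega^b_{Z/Y})(m-b)[-b],\qquad0\le m<\min(b,j).
\]
In particular, $\Ks_{\et}(Y)=\Ks_v(Y)$ for every perfectoid space $Y$
over $C$.
\end{thm}

\begin{proof}
The third terms of both sequences in \eqref{eq:two} are finitary, by
Proposition \ref{prop:K}(2). So the equivalences follow from
Proposition \ref{prop:finitary}, Proposition \ref{prop:K}(1) and
\eqref{eq:prod}. By Proposition \ref{prop:gr},
\begin{equation}\label{eq:Dgr}
D(Z,\gr^m)=R\Gamma_{\et}(Z,t^{>m}R\nu_*\Os(m)).
\end{equation}
Together with \eqref{eq:Rnu}, this gives the filtration.
\end{proof}

\subsection{The additive case}
Until \S\ref{sec:rel}, $X$ is a smooth proper rigid space over $C$.
We abbreviate $H^i=H^i_{\et}(X,\Q_p)$. The primitive comparison
theorem \cite[Thm.~5.1]{Sch13a} gives
$H^i\otimes_{\Q_p}C=H^i_v(X,\Os)$. By the five lemma, the cup product
maps
\begin{equation}\label{eq:prim}
H^i\otimes_{\Q_p}\Fil^mB_j\xrightarrow{\ \sim\ }H^i_v(X,\Fil^m\D_j)
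\end{equation}
are isomorphisms as well.

The Leray spectral sequence for $\nu$ and $\Os$ degenerates
\cite[Thm.~13.3]{BMS}. Lifts $\X$ of $X$ to $\BdR/\xi^2$ exist, and
each of them splits the resulting filtration, naturally in $\X$
\cite[Props.~7.2.5 and 7.4.4]{Guo}. Using the corresponding
decomposition \eqref{eq:HT}, we define
\[
W^i_m=\bigoplus_{a+b=i,\ b>m}H^a(X,\Omega^b_X)(m-b)
\ \subset\ H^i\otimes_{\Q_p}C(m).
\]

\begin{proposition}\label{prop:add}
For $0\le m<j$, let $\sigma_{j,m}\colon C(m)\to\Fil^mB_j$ be a
$\Q_p$-linear section of the projection. Then the composite
\[
\bigoplus_{0\le m<j}W^i_m
\xrightarrow{\ \sum1\otimes\sigma_{j,m}\ }H^i\otimes_{\Q_p}B_j
=H^i_v(X,\D_j)\longrightarrow H^iD(X,\D_j)
\]
is bijective.
\end{proposition}

\begin{proof}
By \eqref{eq:Dgr} and degeneration, $H^iD(X,\gr^m)$ is the quotient
of $H^i\otimes C(m)$ by the summands with $b\le m$. So $W^i_m$ maps
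bijectively onto it. This map factors through $H^iD(X,\Fil^m\D_j)$,
by means of $\sigma_{j,m}$. As this holds for every $i$, the long
exact sequence breaks into short exact sequences
\[
0\to H^iD(X,\Fil^{m+1}\D_j)\to H^iD(X,\Fil^m\D_j)\to
H^iD(X,\gr^m)\to0,
\]
and $W^i_m$ splits them. We conclude by descending induction on $m$.
\end{proof}

\subsection{Exponentials}
For $r\ge0$, let $\Ks^{(r)}$ be the fibre product of
$p^r\colon\Ks\to\Ks$ and $\Ks^\circ\to\Ks$. The fibre of the
projection $q_r\colon\Ks^{(r)}\to\Ks^\circ$ is $(\Ks/p^r)[-1]$. So
the restriction of $\Ks^{(r)}$ to $\Perf_C$ is complete in the sense
of \S\ref{sec:complete}. We have $\widehat\Ks=\varinjlim_r\Ks^{(r)}$,
and $\log$ restricts to $p^{-r}q_r$ on $\Ks^{(r)}$. In particular,
$\pi_k\widehat\Ks(C)$ is a $\Z_p$-module, and the colimit of the
pairings \eqref{eq:pairing} is a natural map
\begin{equation}\label{eq:pairhat}
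A^i(X)\otimes_{\Z_p}\pi_k\widehat\Ks(C)\longrightarrow
\widehat K^v_{k-i}(X).
\end{equation}
We write $\log_j$ for the component of $\log$ with values in
$\D_j[2j-1]$.

\begin{lemma}\label{lem:triangular}
\begin{enumerate}
\item There is an exact sequence of $\Z_p$-modules
\[
0\to\Q_p/\Z_p(j)\to\pi_{2j-1}\widehat\Ks(C)\xrightarrow{\log}B_j\to0 .
\]
\item Let $e\in\pi_{2j-1}\widehat\Ks(C)$ and $\alpha\in A^i(X)$. Then
$\log_{j'}(\alpha\cdot e)=0$ for $j'<j$, and
$\log_j(\alpha\cdot e)=\alpha\otimes\log(e)$ in
$H^i\otimes B_j=H^i_v(X,\D_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work on $\Perf_C$, where $\D_j$ is concentrated in degree $0$. The
homotopy of $\Ls(C)$ then lies in odd degrees. That of $\Ts(C)$ lies
in even degrees, by Proposition \ref{prop:K}(3). So \eqref{eq:two}
gives the sequence in (1) as a sequence of abelian groups.

It remains to prove $\Z_p$-linearity and (2). By naturality of the
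pairing in $q_r$, we may replace $\widehat\Ks$ by $\Ks^\circ$. Let
$P=\pi_{2j-1}\Ks^\circ$, so that $P[1/p]=\D_j$, and let $e\in P(C)$.

We claim that the map $\underline{\Z_p}\to P^\#\to\D_j$ attached to
$e$ is $\lambda\mapsto\lambda\log(e)$. The two maps agree on $\Z$. A
map of sheaves $\underline{\Z_p}\to\Os$ is a continuous function
$\Z_p\to C$, so it vanishes if it vanishes on $\Z$. The same then
holds for maps to $\D_j$, by induction along the Hodge filtration.
This proves the claim, and with it the $\Z_p$-linearity.

The class $e$ lifts to the complete presheaf $\Ks^\circ_{\ge2j-1}$,
and hence so does $\alpha\cdot e$. For degree reasons, the map
$\Ks^\circ_{\ge2j-1}\to\D_{j'}[2j'-1]$ is null if $j'<j$, and it
factors through $P[2j-1]$ if $j'=j$. Now (2) follows from the claim
and the description of the pairing for $P$ at the end of
\S\ref{sec:complete}.
\end{proof}

\begin{definition}\label{def:exp}
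A \emph{system of exponentials} for $C$ consists of $\Z_p$-linear
sections
\[
\Exp_j\colon B_j\to\pi_{2j-1}\widehat\Ks(C)\qquad(j\ge1)
\]
of the logarithm, together with sections $\sigma_{j,m}$ as in
Proposition \ref{prop:add}.
\end{definition}

Such systems exist by Lemma \ref{lem:triangular}(1), because
$\Q_p/\Z_p$ is an injective $\Z_p$-module. We fix one. By
\eqref{eq:A}, we have $H^i\otimes_{\Q_p}B_j=A^i(X)\otimes_{\Z_p}B_j$.
So \eqref{eq:pairhat} yields a homomorphism, natural in $X$,
\[
\Exp_X\colon\bigoplus_{j\ge1}H^{2j-1-n}\otimes_{\Q_p}B_j
\longrightarrow\widehat K_n^v(X),\qquad
\alpha\otimes x\mapsto\alpha\cdot\Exp_j(x).
\]
Only finitely many summands are non-zero.

\begin{thm}\label{thm:log}
For $\tau\in\{\et,v\}$ and $n\in\Z$, the sequence
\[
0\to K^{\et}_{n+1}(X;\Q_p/\Z_p)\to\widehat K^\tau_n(X)
\xrightarrow{\log}\bigoplus_{j\ge1}H_\tau^{2j-1-n}(X,\D_j)\to0
\]
is exact.
\end{thm}

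\begin{proof}
The groups $H^i_\tau(X,\D_j)$ vanish for $i>2\dim X$, by Proposition
\ref{prop:gr} and \eqref{eq:Rnu}. So the last term is
$\pi_n\Ls_\tau(X)$, by \eqref{eq:prod}.

By Lemma \ref{lem:triangular}(2), the map $\log\circ\Exp_X$ is
triangular with respect to $j$, and its diagonal entries are the
isomorphisms \eqref{eq:prim}. It is therefore bijective. Hence
$\pi_n\Ls_v(X)\to\pi_n\Ts_v(X)$ vanishes for all $n$. Since
$\Ts_{\et}(X)=\Ts_v(X)$, the map
$\pi_n\Ls_{\et}(X)\to\pi_n\Ts_{\et}(X)$ factors through the previous
one, so it vanishes too. The theorem now follows from \eqref{eq:two}.
\end{proof}

\subsection{The decomposition}
\begin{thm}\label{thm:main}
Let $\X$ be a $\BdR/\xi^2$-lift of $X$, and fix a system of
exponentials for $C$. Put
\[
W_n=\bigoplus_{j\ge1}\ \bigoplus_{0\le m<j}W_m^{2j-1-n},
\]
and let $s\colon W_n\to\widehat K_n^v(X)\to K_n^v(X)$ be the map
given by $\Exp_X\circ(1\otimes\sigma_{j,m})$ on the summand $(j,m)$.
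Then
\[
K_n^{\et}(X)\oplus W_n\longrightarrow K_n^v(X)
\]
is an isomorphism for every $n\in\Z$, natural in $\X$. The same holds
with $\widehat K$ in place of $K$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:local}, we may consider the composite
\[
W_n\xrightarrow{\ s\ }K_n^v(X)\longrightarrow\pi_nD(X,\Ks)
=\bigoplus_{j\ge1}H^{2j-1-n}D(X,\D_j).
\]
It is computed by applying $\log$ to the lift of $s$ to
$\widehat K_n^v(X)$. By Lemma \ref{lem:triangular}(2), it is
triangular with respect to $j$, and its diagonal entries are the
bijections of Proposition \ref{prop:add}. So it is bijective for
every $n$.

The long exact sequence of $\Ks_{\et}(X)\to\Ks_v(X)\to D(X,\Ks)$
therefore breaks into short exact sequences
\[
0\to K_n^{\et}(X)\to K_n^v(X)\to\pi_nD(X,\Ks)\to0,
\]
and $s$ splits them. The same argument applies to $\widehat\Ks$.
Finally, $\Exp_X$ is natural in $X$, and the subspaces $W^i_m$ are
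natural in $\X$.
\end{proof}

\begin{remark}
For a locally $p$-divisible rigid group $G$, the analogue of
\eqref{eq:pairhat} is the map
$H^i_{\et}(X,\Z_p)\otimes_{\Z_p}\widehat G(C)\to H^i_v(X,\widehat G)$.
With it, the argument above also gives \cite[Thm.~1.1]{Ger}, without
using representability. It does not cover the non-constant groups over
$X$ treated in \cite{Ger}.
\end{remark}

\subsection{Smooth proper families}\label{sec:rel}
Let $\pi\colon X\to S$ be a smooth proper morphism of seminormal
rigid spaces over $C$, and write $X_Y=X\times_SY$. For a presheaf of
spectra $F$ on $\As$, let $\mathbf H^i_\tau(F)$ be the \'etale sheaf
on $\Perf_S$ attached to $Y\mapsto\pi_{-i}F_\tau(X_Y)$. Thus
$\mathbf K_n^\tau=\mathbf H_\tau^{-n}(\Ks)$ and
$\widehat{\mathbf K}_n^\tau=\mathbf H_\tau^{-n}(\widehat\Ks)$. We use
two known facts.
\begin{enumerate}
\item[(F1)] The \'etale sheaves attached to
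$Y\mapsto H^a_{\et}(X_Y,\Omega^b_{X_Y/Y})$ and
$Y\mapsto H^i_v(X_Y,\Os)$ are vector bundles on $\Perf_S$. The first
is the pullback of $R^a\pi_*\Omega^b_{X/S}$. The Hodge--Tate spectral
sequence relating them degenerates. See
\cite[Thm.~5.7 and Cor.~5.12]{HeuR} and \cite[\S\S3.3--3.5]{Ger}.
\item[(F2)] The sheaves $\mathbf H^i_{\et}(\Z/p^r)$ are pulled back
from local systems on $S$. See \cite[Thm.~10.5.1]{SW} and
\cite[Prop.~3.16]{Ger}.
\end{enumerate}

\begin{thm}\label{thm:rel}
Let $n\in\Z$.
\begin{enumerate}
\item For $\tau\in\{\et,v\}$, there is an exact sequence of \'etale
sheaves
\[
0\to\mathbf H_{\et}^{-n-1}(\Ts)\to\widehat{\mathbf K}_n^\tau
\xrightarrow{\log}\bigoplus_{j\ge1}\mathbf H_\tau^{2j-1-n}(\D_j)\to0,
\]
whose last term is a successive extension of vector bundles.
\item The map $\mathbf K_n^{\et}\to\mathbf K_n^v$ is injective. Its
cokernel is a successive extension of the vector bundles
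$R^a\pi_*\Omega^b_{X/S}(m-b)$, where $j\ge1$, $a+b=2j-1-n$ and
$0\le m<\min(b,j)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $S$ is affinoid. Let $d$ bound the dimension of
the fibres. By a point we mean a map $\Spa(C',\Os_{C'})\to S$ with
$C'$ algebraically closed. The value of $\mathbf H^i_\tau(F)$ at a
point is the corresponding group for the fibre, and the preceding
results apply to that fibre over $C'$. Say that a sheaf is
\emph{detected by points} if a section over $Y$ vanishes as soon as
it vanishes at every point mapping to $Y$. This holds for vector
bundles, and it is stable under extensions.

\emph{Step 1: the sheaves $\D_j$.} We show by descending induction on
$m$ that, for all $i$, the sheaf $\mathbf H^i_v(\Fil^m\D_j)$ is
detected by points and $\mathbf H^i_{\et}(\Fil^m\D_j)$ injects into
it. Both statements hold for $\gr^m$, by (F1) and Proposition
\ref{prop:gr}. The connecting map
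\[
\mathbf H^i_v(\gr^m)\to\mathbf H^{i+1}_v(\Fil^{m+1}\D_j)
\]
vanishes at points by \eqref{eq:prim}. So it vanishes, by the
induction hypothesis. The \'etale connecting map then vanishes as
well, by injectivity. We obtain a map between two short exact
sequences, which proves both statements for $\Fil^m\D_j$.

It follows that $\mathbf H^i_\tau(\D_j)$ is a successive extension of
vector bundles. By the snake lemma and (F1), the cokernel of
$\mathbf H^i_{\et}(\D_j)\to\mathbf H^i_v(\D_j)$ is a successive
extension of the $R^a\pi_*\Omega^b_{X/S}(m-b)$ with $a+b=i$ and
$0\le m<\min(b,j)$.

A finite affinoid cover of $X$ bounds the cohomological degrees of
vector bundles on $X_Y$, independently of $Y$. So only finitely many
$j$ contribute to \eqref{eq:prod} in each degree, and
$\mathbf H^{-n}_\tau(\Ls)=\bigoplus_j\mathbf H_\tau^{2j-1-n}(\D_j)$.

\emph{Step 2: the sheaves $\mathbf H^i_{\et}(\Ts)$ are detected by
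points.} On an affinoid perfectoid space, an $\mathbb F_p$-local
system has no cohomology in degrees above $1$, by the Artin--Schreier
sequence on the tilt. Hence (F2) gives
$H^i_{\et}(X_Y,\Q_p/\Z_p)=0$ for $i>2d+1$. By Proposition
\ref{prop:K}(3), in any given degree we may thus replace $\Ts$ by a
truncation $\Ts_{\le N}$.

So $\mathbf H^i_{\et}(\Ts)$ is obtained from filtered colimits of
local systems by finitely many kernels, cokernels and extensions. For
such a sheaf, the \'etale stalks are the values at geometric points,
and they do not change under passage to the rank one generalization.
It is therefore detected by points.

\emph{Step 3: conclusion.} The map
$\mathbf H^i_\tau(\Ls)\to\mathbf H^i_\tau(\Ts)=\mathbf H^i_{\et}(\Ts)$
vanishes at points by Theorem \ref{thm:log}. By Step 2 it vanishes,
which proves (1).

Let $\mathbf Q_n$ be the \'etale sheaf attached to
$Y\mapsto\pi_nD(X_Y,\Ks)$. By Theorem \ref{thm:local} and Step 1, it
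is the cokernel of the injection
$\mathbf H^{-n}_{\et}(\Ls)\to\mathbf H^{-n}_v(\Ls)$, so it has the
stated filtration. By (1), the map
$\widehat{\mathbf K}^v_n\to\mathbf Q_n$ is surjective, and it factors
through $\mathbf K_n^v$. As this holds for all $n$, the sequences
\[
0\to\mathbf K_n^{\et}\to\mathbf K_n^v\to\mathbf Q_n\to0
\]
are exact.
\end{proof}

\subsection{Application to $v$-vector bundles}
Let $X$ again be a smooth proper rigid space over $C$. On an affinoid
perfectoid space $Y$, the $v$-vector bundles are the finite
projective $\Os(Y)$-modules \cite[Lemma 17.1.8]{SW}. Restriction thus
defines maps of spectra
\[
K(\Vect(X_v))\to\varprojlim_{Y\in\Perf_X}K(\Os(Y))\to\Ks_v(X).
\]
We write $[V]\in K_0^v(X)$ for the class of a $v$-vector bundle $V$.
For a finitary presheaf, we omit the topology from the notation, as
Proposition \ref{prop:finitary} allows.

\begin{cor}\label{cor:bundles}
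A lift $\X$ and a system of exponentials determine a homomorphism
\[
c\colon K_0(\Vect(X_v))\to K_0^{\et}(X),
\]
natural in $\X$, with the following properties.
\begin{enumerate}
\item If $V$ is an analytic vector bundle, then $c(V)$ is its usual
class.
\item For every $N\ge1$, the classes $c(V)$ and $[V]$ have the same
image in $\pi_0(\Ks/N)(X)$.
\item They also have the same image in $\pi_0(\overline\Ks[1/p])(X)$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $c(V)$ be the first component of $[V]$ in the decomposition of
Theorem \ref{thm:main}. Then (1) is clear, and $[V]-c(V)$ lies in
$s(W_n)$ for $n=0$. This group is divisible, which gives (2). It
comes from $\widehat K_0^v(X)$, which gives (3) by \eqref{eq:two}.
\end{proof}

\end{document}
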